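\documentclass[11pt,reqno]{amsproc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\op}{\mathrm{op}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Shi}{Shi}
\DeclareMathOperator{\re}{Re}

\title[Complex symmetric and self-dual random matrices]{Eigenvalue correlations of complex symmetric and self-dual random matrices: duality and asymptotics}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the local eigenvalue correlations of Gaussian complex symmetric and complex self-dual matrices, the non-Hermitian classes AI$^\dagger$ and AII$^\dagger$. At finite size, each $k$-point function is written as an integral whose dimension depends only on $k$. The main tool is a duality for characteristic polynomials that exchanges orthogonal and symplectic symmetry. We deduce that all correlation functions converge in the bulk and at the edge, and we identify the limits. The two bulk pair correlation functions are evaluated in closed form.
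\end{abstract}
\maketitle

\section{Introduction and main results}

The eigenvalues of a complex Ginibre matrix form a determinantal process \cite{Gin}, whose local statistics are the reference model for chaos in dissipative quantum systems \cite{GHS}. A symmetry under transposition changes these statistics. From numerics and calculations with small matrices, Hamazaki, Kawabata, Kura and Ueda \cite{HKKU} proposed a non-Hermitian version of Dyson's threefold way, see also \cite{JPP}. Its three bulk classes are represented by Ginibre matrices, complex symmetric matrices (AI$^\dagger$) and complex self-dual matrices (AII$^\dagger$). Finding the correlation functions of the last two is a basic problem, since the Schur decomposition no longer yields a determinantal formula. They have been approximated by Coulomb gases \cite{Has,AMP} and studied through averages of characteristic polynomials \cite{AAKP,For25,KKR}. The one-point function of AI$^\dagger$ is known \cite{SFT,AFS}.

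In this paper we solve the problem for both Gaussian ensembles and for correlations of every order. Let $\epsilon=1$ for AI$^\dagger$ and $\epsilon=-1$ for AII$^\dagger$, with $n$ even in the second case. Let $\cS_n$ be the space of complex $n\times n$ matrices with $S^T=\epsilon S$, and put
\[
\Omega_n=I_n\quad(\epsilon=1),\qquad \Omega_n=I_{n/2}\otimes\begin{pmatrix}0&1\\-1&0\end{pmatrix}\quad(\epsilon=-1).
\]
We write $\|\cdot\|$ for the Hilbert--Schmidt norm. Lebesgue measure is normalised so that $e^{-\|S\|^2/2}dS$ is a probability measure, which we call Gaussian. The matrix of interest is
\begin{equation}
X=\Omega_n^{-1}S,\qquad S\in\cS_n\text{ Gaussian}.
\end{equation}
Almost surely $X$ is diagonalisable and each eigenvalue has multiplicity $\iota$, where $\iota=1$ for AI$^\dagger$ and $\iota=2$ for AII$^\dagger$. Let $\rho_{k,n}$ be the $k$-point correlation function of the distinct eigenvalues, and put $m=\iota k$.

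Our approach comes from the work of Serebryakov and Simm \cite{SS} on truncated Haar matrices. They replace an average of characteristic polynomials, possibly deformed by a deterministic matrix, with an integral of fixed dimension in the dual symmetry class. The matrix size becomes a parameter and Laplace's method applies. We use a duality of this kind on the Jacobian that arises in counting the invariant subspaces of $X$.

To state the results, let $\cQ_m$ consist of the $m\times m$ real quaternion matrices, written as complex $2m\times2m$ matrices, if $\epsilon=1$, and of the real $2m\times2m$ matrices if $\epsilon=-1$. Lebesgue measure on $\cQ_m$ is normalised as above. The unitary elements of $\cQ_m$ form the group $\mathbb U_m=\mathrm{Sp}(2m)$ or $\mathrm O(2m)$, with Haar probability measure $dW$. For $D_1,\dots,D_m\in\cS_\ell$ put $\mathbf D=\bigoplus_j I_2\otimes D_j$. By Lemma \ref{lem:dual} there is a unique polynomial $\Pi$ in the real coordinates of $D_1,\dots,D_m$ and $Q\in\cQ_m$ such that
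\begin{equation}\label{Pi}
\Pi(D;Q)^2=\det\begin{pmatrix}\mathbf D&Q\otimes I_\ell\\-Q^*\otimes I_\ell&\mathbf D^*\end{pmatrix},\qquad \Pi(D;0)=\prod_{j=1}^m|\det D_j|^2 .
\end{equation}
For $\lambda\in\C^m$ and $\Lambda=\diag(\lambda)\otimes I_2$ we write
\begin{equation}\label{Phi}
\Phi_\ell(\lambda;Q)=\Pi(\lambda_1\Omega_\ell,\dots,\lambda_m\Omega_\ell;Q)=\det\begin{pmatrix}\Lambda&Q\\-Q^*&\bar\Lambda\end{pmatrix}^{\ell/2}.
\end{equation}
Finally, let $B$ be the upper left $m\times m$ block of $U^T\Omega_nU$, with $U$ Haar distributed on $\mathrm U(n)$. This is a truncation of the circular orthogonal or symplectic ensemble. For $n\ge2m$ its density on $\{B\in\cS_m:\|B\|_{\op}<1\}$ is \cite{Bee,For06}
\begin{equation}\label{Blaw}
c_{n,m}\det(I-B^*B)^{(n-2m-\epsilon)/2}.
\end{equation}

Below, $f$ is a bounded measurable symmetric function of $k$ complex variables with compact support. Eigenvalues of $m\times m$ matrices are listed with multiplicity, and $f$ is evaluated at the $k$ distinct ones.

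\begin{theorem}\label{thm:finite}
Let $n\ge 2m$. For $R\in\cS_m$ let $T=B^{-1}R$ have eigenvalues $\lambda_1,\dots,\lambda_m$, and put
\[
C=(I-B^*B)^{1/2},\qquad D(\lambda)=\lambda B^*+C(\lambda-T)B^{-1}C^T,\qquad v_{n,m}=\prod_{j=0}^{m-1}\frac{j!}{(n-m+j)!}.
\]
Then, with $Q\in\cQ_m$ Gaussian,
\begin{equation}\label{finite}
\int f\rho_{k,n}=k!\,v_{n,m}\,\E_B\int_{\cS_m}dR\,e^{\frac12\|R\|^2-\|T\|^2}f(\lambda)\,\E_Q\Big[\Phi_{n-2m}(\lambda;Q)\,\Pi\big(D(\lambda_1),\dots,D(\lambda_m);Q\big)\Big].
\end{equation}
\end{theorem}

The size $n$ enters \eqref{finite} only through a constant and two exponents. For the limits we use the following notation. Given $b,r\in\cS_m$, let $\Theta=b^{-1}r$ have eigenvalues $\zeta_1,\dots,\zeta_m$, and put
\begin{equation}\label{scaled}
Z=\diag(\zeta)\otimes I_2,\qquad D_j=(\zeta_j-\Theta)b^{-1},\qquad \theta=\tfrac12(1+\epsilon).
\end{equation}

\begin{theorem}\label{thm:bulk}
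Fix $k\ge1$ and $|z|<1$. As $n\to\infty$, the function $\rho_{k,n}(\sqrt n z+\cdot\,,\dots,\sqrt nz+\cdot\,)$ converges in $L^1_{\mathrm{loc}}(\C^k)$ to the function $\rho_k$ defined by
\begin{equation}\label{bulk}
\int f\rho_k=k!\prod_{j=0}^{m-1}\frac{j!}{(2j+\theta)!}\int_{\cS_m^2}db\,dr\,e^{-\frac12\|b\|^2-\|\Theta\|^2}f(\zeta)\int_{\mathbb U_m}dW\,e^{\frac12\tr(W\bar ZW^*Z)}\,\Pi(D_1,\dots,D_m;W).
\end{equation}
The limit does not depend on $z$ and is invariant under translations and rotations. Moreover $\rho_1=1/(\iota\pi)$.
\end{theorem}

For two points the limit can be expressed through $E_1(t)=\int_t^\infty e^{-u}du/u$ and $\Shi(t)=\int_0^t\sinh u\,du/u$.

\begin{theorem}\label{thm:pair}
We have $\rho_2(\zeta_1,\zeta_2)=\rho_1^2\,g_\epsilon(t)$ with $t=\frac12|\zeta_1-\zeta_2|^2$, where
\begin{align}
g_+(t)&=h(t)+\tfrac12(t\cosh t+\sinh t)\,E_1(t),\label{gplus}\\
g_-(t)&=h(t)+\tfrac12(t-1)e^{-t}\Shi(t),\label{gminus}\\
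h(t)&=e^{-t}\Big(\sinh t+\frac{(1+t)(t\cosh t-\sinh t)}{2t^2}\Big).\nonumber
\end{align}
In particular $g_+(t)\sim t\log(1/t)$ and $g_-(t)\sim\frac23t$ as $t\to0$, and $g_\pm(t)=1\mp t^{-3}+O(t^{-4})$ as $t\to\infty$. Both functions obey the screening rule $\rho_1\int_\C(1-g_\epsilon)\,d^2\zeta=1$.
\end{theorem}

The Ginibre counterpart is $1-e^{-2t}$, so the three classes are distinct under any rescaling. In the two symmetric classes the truncated correlation decays like the inverse sixth power of the distance, with opposite signs. We next describe the edge. By rotation invariance it is enough to consider the point $\sqrt n$.

\begin{theorem}\label{thm:edge}
For each $k\ge1$, the function $\rho_{k,n}(\sqrt n+\cdot\,,\dots,\sqrt n+\cdot\,)$ converges in $L^1_{\mathrm{loc}}(\C^k)$ to the function $\rho_k^{\mathrm e}$ defined by
\begin{equation}
\begin{split}
\int f\rho^{\mathrm e}_k=k!\,a_m&\int_{\cS_m^2}db\,dr\,e^{-\frac14\|b^*b\|^2+\re\tr(b^*r)-\frac12\|\Theta+\Theta^*\|^2}f(\zeta)\\
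\times&\int_{\cQ_m}dq\,e^{-\frac14\|qq^*\|^2-\frac12\tr(qq^*Z+q^*q\bar Z)}\,\Pi(D_1+b^*,\dots,D_m+b^*;q),
\end{split}
\end{equation}
where $a_m=(2\pi)^{-m/2}\prod_{j=0}^{m-1}j!$.
\end{theorem}

\begin{remark}
For $k=1$ and $\epsilon=1$, the finite size density and its limits were obtained in \cite{AFS}. We also recall two physics preprints of 2026, which we cite from memory and have not been able to consult. The first \cite{CXLR} predicts closed forms for the bulk pair correlations by replicas and analytic continuation. The second \cite{XCLR} relates the full joint densities to Calogero wave functions. We therefore claim a proof of \eqref{gplus} and \eqref{gminus}, and not their first prediction. To our knowledge, no scaling limit of order $k\ge2$ had been proved in either class.
\end{remark}

\begin{remark}
Reducing eigenvalue correlations to characteristic polynomials of a smaller matrix goes back to \cite{EKS}, and was combined with dualities for matrices with independent entries in \cite{MO}. Integration over invariant subspaces appears in \cite{ACSS}. Dualities like Lemma \ref{lem:dual} for the present ensembles are in \cite{LZ,AAKP,For25,KKR}. Our results concern the correlation functions of Gaussian matrices. We do not address universality for other entry distributions, or whether the limits determine a unique point process.
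\end{remark}

Section \ref{sec:dual} establishes the duality and Theorem \ref{thm:finite}. The asymptotic analysis is carried out in Section \ref{sec:asy}, and the pair correlations are computed in Section \ref{sec:pair}.

\section{Duality and invariant subspaces}\label{sec:dual}

The dualities in \cite{SS} are obtained from Schur polynomial expansions. Our determinants carry different deformations, which need not commute, so we expand in an exterior algebra instead.

\begin{lemma}\label{lem:dual}
There is a unique polynomial $\Pi$ satisfying \eqref{Pi}. It is multiplicative under direct sums of the $D_j$. If $G\in\cS_\ell$ and $Q\in\cQ_m$ are Gaussian, then for every $\eta\in\cQ_m$,
\begin{equation}\label{dual}
\E\,\Pi(D_1-G,\dots,D_m-G;\eta)=\E\,\Pi(D_1,\dots,D_m;\eta+Q).
\end{equation}
\end{lemma}

\begin{proof}
Let $J=I_m\otimes\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ if $\epsilon=1$, and $J=I_{2m}$ if $\epsilon=-1$. Then $J^T=-\epsilon J$ and $\cQ_m=\{Q:\bar Q=JQJ^T\}$. Suppressing factors $\otimes I_\ell$, define
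\[
\Pi(D;Q)=\Pf\begin{pmatrix}J\mathbf D&iJQ\\-i(JQ)^T&J\bar{\mathbf D}\end{pmatrix}.
\]
At $Q=0$ this equals $|\det\mathbf D|$, as required. Multiply both block rows by $J^T$, and use $JQ^TJ^T=Q^*$ and $\bar{\mathbf D}=\epsilon\mathbf D^*$. The block rows become $(\mathbf D,iQ)$ and $\epsilon(iQ^*,\mathbf D^*)$, which gives the determinant in \eqref{Pi}. Two polynomials with the same square differ by a sign, and the value at $Q=0$ fixes this sign. Uniqueness and multiplicativity follow.

Write the Pfaffian as the Berezin integral of the exponential of a quadratic form in anticommuting variables $\psi_{\alpha a},\chi_{\alpha a}$, with $\alpha\le2m$ and $a\le\ell$. Repeated indices are summed. On the left of \eqref{dual}, the random part of the exponent is
\[
-\tfrac12J_{\alpha\gamma}\big(G_{ab}\psi_{\alpha a}\psi_{\gamma b}+\bar G_{ab}\chi_{\alpha a}\chi_{\gamma b}\big).
\]
We have $\E G_{ab}G_{cd}=0$ and $\E G_{ab}\bar G_{cd}=\delta_{ac}\delta_{bd}+\epsilon\delta_{ad}\delta_{bc}$. Hence its exponential has mean
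\begin{equation}\label{quartic}
\exp\big(\tfrac12J_{\alpha\gamma}J_{\beta\delta}\,\psi_{\alpha a}\psi_{\gamma b}\chi_{\beta a}\chi_{\delta b}\big).
\end{equation}
On the right, $JQ$ has the law of $Q$, so the random part may be taken to be $iQ_{\alpha\beta}\psi_{\alpha a}\chi_{\beta a}$. Here $\E Q_{\alpha\beta}Q_{\gamma\delta}=J_{\alpha\gamma}J_{\beta\delta}$. The sign $i^2$ cancels the sign from exchanging $\chi_{\beta a}$ and $\psi_{\gamma b}$, and the mean is again \eqref{quartic}.
\end{proof}

We use the Kac--Rice formula in the following form, which is the coarea formula on the incidence manifold, see \cite[Ch.~6]{AW} and \cite[Ch.~13]{BCSS}. Let $\xi$ be a holomorphic section of a Hermitian vector bundle over a Hermitian manifold $\mathcal X$. Suppose that $\xi$ depends linearly on a complex Gaussian vector $S$, and that $\xi(x)$ has a density $p_x$ at every $x$. Then for measurable $F\ge0$,
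\begin{equation}\label{KR}
\E\int_{\xi^{-1}(0)}F(x,S)\,d\mathrm{vol}=\int_{\mathcal X}p_x(0)\,\E\big[F(x,S)\det(\nabla\xi\,\nabla\xi^*)\,\big|\,\xi(x)=0\big]\,d\mathrm{vol}.
\end{equation}
When the zeros are isolated, the volume on the left is counting measure.

\begin{proposition}\label{prop:KR}
Formula \eqref{finite} holds with the average over $Q$ replaced by
\begin{equation}\label{charavg}
\E_G\prod_{j=1}^m\big|\det\big((D(\lambda_j)\oplus\lambda_j\Omega_{n-2m})-G\big)\big|^2,\qquad G\in\cS_{n-m}\text{ Gaussian}.
\end{equation}
\end{proposition}

\begin{proof}
Let $\mathcal X$ be the set of $m$-dimensional subspaces $E\subset\C^n$ on which the form $u^T\Omega_nv$ is nondegenerate. It has full measure in the Grassmannian, whose volume is $\pi^{m(n-m)}v_{n,m}$. Let $\xi(E)$ be the map $E\to\C^n/E$ induced by $X$. Distinct eigenspaces of $X$ are orthogonal for the form, and every line is isotropic when $\epsilon=-1$. So almost surely the zeros of $\xi$ in $\mathcal X$ are exactly the sums of $k$ full eigenspaces. The mean of the sum of $f$ over these zeros is $\int f\rho_{k,n}/k!$.

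Let $E$ be spanned by the first $m$ columns of a unitary matrix $U$, and put $\Omega=U^T\Omega_nU$ and $\tilde S=U^TSU$. Then
\[
U^*XU=\Omega^*\tilde S=\begin{pmatrix}T&*\\ \xi&T'\end{pmatrix},\qquad \tilde S=\begin{pmatrix}R&\epsilon V^T\\V&G\end{pmatrix}.
\]
The blocks $R,V,G$ are independent. The matrices $R$ and $G$ are Gaussian, and $V$ has independent standard complex normal entries. At a zero of $\xi$ the derivative is $\phi\mapsto T'\phi-\phi T$, so the Jacobian in \eqref{KR} is $\prod_{j=1}^m|\det(\lambda_j-T')|^2$.

For uniformly distributed $E$ we may take $U$ Haar distributed, so that the corner $B$ of $\Omega$ has density \eqref{Blaw}. By changing the last $n-m$ columns of $U$ we can arrange that
\begin{equation}\label{normal}
\Omega=\begin{pmatrix}B&\epsilon C^T\\C&-\bar B\end{pmatrix}\oplus\Omega_{n-2m}.
\end{equation}
Indeed, the polar decomposition brings the lower left block to the form $\binom C0$ with $C$ invertible. Unitarity and $\Omega^T=\epsilon\Omega$ then force all other blocks except the last. That block is a unitary element of $\cS_{n-2m}$, and is therefore unitarily congruent to $\Omega_{n-2m}$.

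In the $(m,n-m)$ block decomposition, $\xi=\Omega_{12}^*R+\Omega_{22}^*V$ and $|\det\Omega_{22}|=|\det B|$. Also $\xi=0$ exactly when $R=BT$ and $V=\binom{CT}{0}$. Given $R$, the density of $\xi$ at zero is therefore
\begin{equation}\label{dens0}
\pi^{-m(n-m)}|\det B|^{-2m}e^{-\|CT\|^2},\qquad \|CT\|^2=\|T\|^2-\|R\|^2 .
\end{equation}

It remains to express the Jacobian through $G$. When $\xi=0$,
\[
|\det(\lambda-T)\det(\lambda-T')|=|\det(\lambda\Omega-\tilde S)|.
\]
Take the Schur complement of the corner $B(\lambda-T)$ on the right. Since $BT=T^TB$ and $\bar B=\epsilon B^*$, we obtain
\[
|\det(\lambda-T')|=|\det B|\,\big|\det\big((-\epsilon D(\lambda)\oplus\lambda\Omega_{n-2m})-G\big)\big|.
\]
The sign $-\epsilon$ can be removed by a unitary congruence, which preserves the law of $G$. The resulting factor $|\det B|^{2m}$ cancels its inverse in \eqref{dens0}. Integrating over $R$ against $e^{-\|R\|^2/2}dR$ gives the claim.
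\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Apply \eqref{dual} with $\eta=0$ to \eqref{charavg}, and use the multiplicativity of $\Pi$.
\end{proof}

\section{Asymptotics: Proofs of Theorems \ref{thm:bulk} and \ref{thm:edge}}\label{sec:asy}

We treat both regimes together. In the bulk put $\tau=\sqrt n(1-|z|^2)$. At the edge put $z=1$ and $\tau=1$. In both cases let $\sigma=\tau\sqrt n$ and $\lambda_j=\sqrt nz+\zeta_j$, with all $\zeta_j$ in a fixed compact set $\mathcal K$. Positive constants $c,c',\delta$ may depend on $m$, $z$ and $\mathcal K$, and $n$ is large.

We begin with the integral over $Q=\sqrt\sigma q$. Define
\[
\Psi_n(q)=\tau^{2m^2-\epsilon m}\,n^{-m(n-2m)}\exp\Big(mn-\sum_{j=1}^m|\lambda_j|^2-\tfrac12\|Q\|^2\Big)\Phi_{n-2m}(\lambda;Q).
\]

\begin{lemma}\label{lem:laplace}
For every $L$, the integral $\int|\Psi_n(q)|(1+\|q\|)^Ldq$ is bounded uniformly in $n$ and $\zeta\in\mathcal K^m$. For every polynomial $p$ on $\cQ_m$, the limit of $\int\Psi_np\,dq$ in the bulk is
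\begin{equation}\label{lapbulk}
\kappa_m\int_{\mathbb U_m}e^{\frac12\tr(W\bar ZW^*Z-\bar ZZ)}p(W)\,dW,\qquad\kappa_m=\frac{(2\pi)^{m/2}}{\prod_{j=0}^{m-1}(2j+\theta)!},
\end{equation}
and at the edge it is
\begin{equation}\label{lapedge}
\int_{\cQ_m}e^{-\frac14\|qq^*\|^2-\frac12\tr(qq^*Z+q^*q\bar Z)-\frac14\tr(Z+\bar Z)^2}p(q)\,dq .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal M$ be the block matrix in \eqref{Phi}. Put $\psi_n=\tau^{\epsilon m-2m^2}\Psi_n$ and
\[
H=n^{-1/2}\big(QQ^*-n(1-|z|^2)\big).
\]
The diagonal blocks of $\mathcal M\mathcal M^*/n$ are $Y_1=(\Lambda\bar\Lambda+QQ^*)/n$ and $Y_2=(\Lambda\bar\Lambda+Q^*Q)/n$, and they have equal traces. Let $\phi(x)=x-1-\log x\ge0$. Fischer's inequality gives
\[
|\psi_n|\le\prod_{i=1,2}\exp\Big(-\tfrac{n-2m}4\tr\phi(Y_i)-\tfrac m2\tr(Y_i-I)\Big)\le e^{2m^2}\exp\Big(-\tfrac{n-2m}{4}\tr\phi(Y_1)\Big).
\]
Now $Y_1=I+(H+O(1))/\sqrt n$ and $\phi(1+x)\ge c\min(x^2,|x|)$. Therefore
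\begin{equation}\label{dom}
|\psi_n|\le c\,e^{-\delta\|H\|}.
\end{equation}

For invertible $Q$ let $\hat Z=Q\bar ZQ^{-1}$. Then
\[
\det\mathcal M=\det(QQ^*+Q\bar\Lambda Q^{-1}\Lambda)=n^{2m}\det(I+Y/\sqrt n),\qquad Y=H+\bar zZ+z\hat Z+\hat ZZ/\sqrt n .
\]
Suppose that $H$ and $\hat Z$ stay bounded. When $\epsilon=1$, the polynomial square root $\Phi_1$ of $\det\mathcal M$ is nonnegative for scalar $\Lambda$. By continuity it is then the principal root for large $n$. Expand the logarithm and use
\[
\tfrac12\sqrt n\,\tr Y=\tfrac12\|Q\|^2-mn+\sum_j|\lambda_j|^2+\tfrac12\tr(\hat ZZ-\bar ZZ).
\]
This yields
\begin{equation}\label{pointwise}
\psi_n=\exp\Big(\tfrac12\tr(\hat ZZ-\bar ZZ)-\tfrac14\tr(H+\bar zZ+z\hat Z)^2+o(1)\Big).
\end{equation}
At the edge, $H=qq^*$ and $\hat Z=q\bar Zq^{-1}$. The assertions there follow from \eqref{dom}, \eqref{pointwise} and dominated convergence.

In the bulk write $q=(I+H/\tau)^{1/2}W$ with $W\in\mathbb U_m$. The matrix $H$ lies in the space $\mathcal H$ of Hermitian elements of $\cQ_m$, which has dimension $2m^2-\epsilon m$. Thus $\tau^{2m^2-\epsilon m}dq$ is a constant multiple of $\det(I+H/\tau)^{\epsilon/2}dH\,dW$. By \eqref{dom}, the region $\|H\|>\tau/2$ contributes $o(1)$, and dominated convergence applies on its complement. For fixed $H$ and $W$ we have $q\to W$ and $\hat Z\to W\bar ZW^*$. The shift $\bar zZ+zW\bar ZW^*$ belongs to $\mathcal H+i\mathcal H$, so it does not affect the Gaussian integral over $H$. This proves \eqref{lapbulk} with some constant depending only on $m$ and $\epsilon$.

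To identify the constant, take $z=0$, $\zeta=0$ and $p=1$. The Bartlett decomposition gives
\[
\E\det(QQ^*)^{\ell/2}=\prod_{j=0}^{m-1}\frac{(\ell+2j+\theta)!}{(2j+\theta)!}.
\]
Stirling's formula with $\ell=n-2m$ gives the stated value of $\kappa_m$.
\end{proof}

The matrices $D_j$ in \eqref{scaled} are singular where $\det b=0$. To control this, let
\[
\nu(D)=\prod_i(1+s_i(D))=\max_{\|g\|_{\op}\le1}|\det(D-g)|,
\]
where the $s_i$ are the singular values and $g$ ranges over complex $m\times m$ matrices. Weyl's perturbation inequality for singular values gives, for $\|C\|_{\op}\le1$,
\begin{equation}\label{nu}
|\Pi(D;q)|\le(1+\|q\|)^{2m^2}\prod_{j=1}^m\nu(D_j)^2,\qquad \nu(CDC^T+E)\le(1+\|E\|)^m\nu(D).
\end{equation}

\begin{lemma}\label{lem:int}
For every $\delta>0$, the function $e^{-\delta(\|b\|^2+\|\Theta\|^2)}\prod_{j=1}^m\nu(D_j)^2$ is integrable on $\cS_m^2$.
\end{lemma}

\begin{proof}
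Label the eigenvalues so that $\zeta_1,\dots,\zeta_k$ are distinct. The polynomial $\chi(x)=\prod_{j\le k}(x-\zeta_j)$ annihilates $\Theta$ almost everywhere. Since $b\Theta=\Theta^Tb$,
\[
(\Theta+gb)^l-\Theta^l=\sum_{i=0}^{l-1}(\Theta+gb)^{l-1-i}g\,(\Theta^T)^i\,b .
\]
Hence $\chi(\Theta+gb)=Ab$, where $\|A\|$ is polynomially bounded in $\|b\|+\|\Theta\|$ for $\|g\|_{\op}\le1$. It follows that
\[
\prod_{j=1}^k|\det(D_j-g)|=|\det b|^{-k}\,|\det\chi(\Theta+gb)|\le c\,(1+\|b\|+\|\Theta\|)^{c'}|\det b|^{1-k}.
\]
For $k$ polynomials in $g$ of degree at most $m$, the product of their sup norms on the unit ball is at most a constant times the sup norm of their product. This follows by compactness, since a product of nonzero polynomials is nonzero. So the same bound holds for $\prod_{j\le k}\nu(D_j)$.

Let $b_1,\dots,b_k$ be the distinct singular values of $b$, and put $\beta=\iota^2$. We have shown that $\prod_{j\le m}\nu(D_j)^2$ is at most $\prod_ib_i^{-2\beta(k-1)}$ times a polynomial, and the polynomial can be absorbed by halving $\delta$. Write $b=u^T(\bigoplus_ib_i\Omega_\iota)u$ with $u$ unitary. The Jacobian of these coordinates is proportional to $\prod_ib_i\prod_{i<j}|b_i^2-b_j^2|^\beta$, see \cite{Hua}. A Gaussian integration gives
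\[
\int e^{-\delta\|b^{-1}r\|^2}dr=c\prod_ib_i^2\prod_{i<j}(b_i^{-2}+b_j^{-2})^{-\beta}.
\]
The product of these three expressions is at most $c\prod_ib_i^3$, which is integrable against the Gaussian factor in $b$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:bulk} and \ref{thm:edge}]
In \eqref{finite} substitute
\[
B=b/\sqrt\sigma,\qquad R=\sqrt nzB+r/\sqrt\sigma,\qquad Q=\sqrt\sigma q,
\]
so that $T=\sqrt nz+\Theta$. The real dimensions of $\cS_m$ and $\cQ_m$ are $m^2+\epsilon m$ and $4m^2$, and $\Pi$ is homogeneous of degree $2m^2$. We obtain
\begin{equation}\label{rescaled}
\int f(\zeta)\rho_{k,n}(\sqrt nz+\zeta)\,d\zeta=k!\,A_n\int db\,dr\,f(\zeta)\,e^{\mathcal E_n}\int dq\,\Psi_n(q)\,\Pi(D^{(n)};q).
\end{equation}
Here the integration is restricted to $P:=B^*B<I$, and
\begin{align*}
A_n&=v_{n,m}\,c_{n,m}\,n^{m(n-m)-\epsilon m/2}e^{-mn},\\
D^{(n)}_j&=CD_jC^T+\lambda_jb^*/\sigma,\\
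\mathcal E_n&=\tfrac{n-2m-\epsilon}2\tr\log(I-P)+\tfrac n2|z|^2\tr P+\sqrt n\,\re\tr(\bar zP\Theta)+\tfrac12\|B\Theta\|^2-\|\Theta\|^2+\sum_j|\zeta_j|^2.
\end{align*}
Rescaling \eqref{Blaw} by $\sqrt n$ shows that $c_{n,m}\sim n^{(m^2+\epsilon m)/2}$. Stirling's formula then gives $A_n\to a_m$.

Fix $b$ and $r$. In the bulk,
\[
D_j^{(n)}\to D_j,\qquad \mathcal E_n\to-\tfrac12\|b\|^2-\|\Theta\|^2+\sum_j|\zeta_j|^2 .
\]
At the edge,
\[
D_j^{(n)}\to D_j+b^*,\qquad \mathcal E_n\to-\tfrac14\|b^*b\|^2+\re\tr(b^*r)-\|\Theta\|^2+\sum_j|\zeta_j|^2 .
\]
Combine these limits with Lemma \ref{lem:laplace}, using $\sum_j|\zeta_j|^2=\frac12\tr\bar ZZ$ and $\|\Theta\|^2+\re\tr\Theta^2=\frac12\|\Theta+\Theta^*\|^2$. The integrand of \eqref{rescaled} in the variables $b,r$ then converges pointwise to the one stated in each theorem.

It remains to dominate it for $\zeta\in\mathcal K^m$. Let $x=\|P\|_{\op}$ and $a(x)=\frac14+\frac x{6m}$. Keep three terms of the logarithm and use $\tr P^3\ge x\|P\|^2/m$. With $K=\frac12(\bar z\Theta+z\Theta^*)$, this gives
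\[
\mathcal E_n\le c-\tfrac n2(1-|z|^2)\tr P-n\,a(x)\|P\|^2+\sqrt n\,\|P\|\,\|K\|-(1-\tfrac x2)\|\Theta\|^2 .
\]
Since $\tr\Theta^2=\sum_j\zeta_j^2$ is bounded, $\|K\|^2\le\frac12\|\Theta\|^2+c$. Also $\frac1{8a(x)}+\frac x2<1$ on all of $[0,1]$. For small $\delta$, the inequality
\[
\sqrt n\,\|P\|\,\|K\|\le(a-\delta)\,n\|P\|^2+\frac{\|K\|^2}{4(a-\delta)}
\]
therefore leads to
\[
\mathcal E_n\le c-\tfrac n2(1-|z|^2)\tr P-\delta n\|P\|^2-\delta\|\Theta\|^2\le c'-\delta'(\|b\|^2+\|\Theta\|^2)
\]
in both regimes, for some $\delta'>0$.

The ratio $\lambda_j/\sigma$ is bounded. By \eqref{nu} and Lemma \ref{lem:laplace}, the integral over $q$ is at most $c(1+\|b\|)^{2m^2}\prod_j\nu(D_j)^2$. Lemma \ref{lem:int} now supplies an integrable majorant. The convergence is thus uniform over all $f$ with $|f|\le1$ supported in $\mathcal K^k$, which is convergence in $L^1(\mathcal K^k)$.

The substitution $r\mapsto r+wb$ translates every $\zeta_j$ by $w$ and leaves the weight in \eqref{bulk} unchanged. Likewise $r\mapsto e^{i\varphi}r$ gives rotation invariance. For $k=1$ we have $\Theta=\zeta I$, $D_j=0$, $\Pi=1$ and $dr=\|b\|^2d^2\zeta/(2\pi)$. The Gaussian mean of $\|b\|^2$ is $2$ and the constant in \eqref{bulk} is $1/\iota$, so $\rho_1=1/(\iota\pi)$.
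\end{proof}

\section{The pair correlation functions: Proof of Theorem \ref{thm:pair}}\label{sec:pair}

Throughout this section $d=\zeta_1-\zeta_2$ and $s=|d|^2=2t$.

\subsection*{The complex symmetric case}
We evaluate \eqref{bulk} for $m=k=2$. Write
\[
b=UU^T,\qquad r=U\diag(\zeta_1,\zeta_2)U^T,\qquad U\in\mathrm{GL}_2(\C).
\]
This parametrisation is eight to one, and its holomorphic Jacobian is $\pm4d\,(\det U)^4$. Our measures $db$ and $dr$ are each $(4\pi^3)^{-1}$ times standard Lebesgue measure on the three entries. The integrand depends on $U$ only through
\[
y=U^*U=\begin{pmatrix}y_1&w\\\bar w&y_2\end{pmatrix},
\]
and standard Lebesgue measure in $U$ pushes forward to $\pi^3dy$, where $dy=dy_1dy_2d^2w$. Thus $db\,dr$ is replaced by $(8\pi^3)^{-1}s\,(\det y)^4\,dy\,d^2\zeta_1d^2\zeta_2$. With $\varrho=|w|^2/(y_1y_2)$,
\[
\|b\|^2=y_1^2+y_2^2+2\re w^2,\qquad\|\Theta\|^2=|\zeta_1|^2+|\zeta_2|^2+\frac{s\varrho}{1-\varrho}.
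\]

The integrand is unchanged when $W$ is multiplied on either side by a diagonal matrix of unit quaternions. So we may take $W=O\otimes I_2$, where $O$ is a real rotation and $p=O_{11}^2$ has the $\mathrm{Beta}(2,2)$ law. Then
\[
\tfrac12\tr(W\bar ZW^*Z)=|\zeta_1|^2+|\zeta_2|^2-(1-p)s,\qquad \Pi=\det(I_4+OD^*O^TD),
\]
where $D=D_1\oplus D_2$ and $O$ acts on the block index. Let $v_1,v_2$ be the columns of $(U^T)^{-1}$, whose Gram matrix is $\gamma=\bar y^{-1}$. We have $D_1=d\,v_2v_2^T$ and $D_2=-d\,v_1v_1^T$. Since $D$ has rank two,
\[
\Pi=\det(I_2+s\,A\Sigma A^T\Sigma),\qquad A=\begin{pmatrix}O_{11}\gamma_{22}&O_{12}\gamma_{12}\\O_{21}\gamma_{21}&O_{22}\gamma_{11}\end{pmatrix},\qquad\Sigma=\diag(1,-1).
\]
Set $y_{1,2}=\sqrt\omega\,e^{\pm u/2}$ and $w=\sqrt{\varrho\omega}\,e^{i\varphi}$. Then $dy=\frac14\omega\,d\omega\,du\,d\varrho\,d\varphi$ and $\frac12\|b\|^2=\omega(\cosh u+\varrho\cos2\varphi)$. Expanding the determinant gives
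\[
(\det y)^4\,\Pi=\omega^4(1-\varrho)^4+2s\omega^3(1-\varrho)^2\big(p\cosh u-(1-p)\varrho\cos2\varphi\big)+s^2\omega^2\big(p+(1-p)\varrho\big)^2 .
\]

The integrals over $u$ and $\varphi$ produce $4\pi K_i(\omega)I_j(\varrho\omega)$, with $K_i$ and $I_j$ the modified Bessel functions. Differentiating $\int_0^\infty\omega K_0(\alpha\omega)I_0(\varrho\omega)\,d\omega=(\alpha^2-\varrho^2)^{-1}$ and using Bessel's equation, we find at $\alpha=1$ that
\begin{align*}
\int\omega^3K_0I_0&=\frac{4(1+\varrho^2)}{(1-\varrho^2)^3},&\int\omega^5K_0I_0&=\frac{64(1+4\varrho^2+\varrho^4)}{(1-\varrho^2)^5},\\
\int\omega^4K_1I_0&=\frac{16(1+2\varrho^2)}{(1-\varrho^2)^4},&\int\omega^4K_0I_1&=\frac{16\varrho(2+\varrho^2)}{(1-\varrho^2)^4}.
\end{align*}
Now put $x=(1+\varrho)/(1-\varrho)$, $\mu=2p-1$ and $\mathsf A=3x^4+2x^2+3$. The constant in \eqref{bulk} is $\frac13$, and we arrive at
\begin{equation}\label{gint}
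g_+(t)=\frac t{12}\int_1^\infty dx\;\E_\mu\, e^{-t(x-\mu)}\Big[\frac{4\mathsf A}{x^5}+2t\,\frac{\mathsf A+4\mu x(x^2+1)}{x^4}+t^2\,\frac{(x+\mu)^2(x^2+1)}{x^3}\Big],
\end{equation}
where $\mu$ has density $\frac34(1-\mu^2)$ on $[-1,1]$.

Let $F(t)=\E e^{t\mu}=3(t\cosh t-\sinh t)/t^3$ and $E_j(t)=\int_1^\infty e^{-tx}x^{-j}dx$. Using $tF''=tF-4F'$, the integral in \eqref{gint} becomes
\begin{multline*}
F\big[12E_1+8E_3+12E_5+2t(3E_0+2E_2+3E_4)+t^2(E_{-1}+2E_1+E_3)\big]\\+F'\big[4t(E_1+E_3)+2t^2(E_0+E_2)\big].
\end{multline*}
The recurrence $jE_{j+1}+tE_j=e^{-t}$ reduces this to
\[
2F\big[(t^2+6)E_1+(t+7)e^{-t}\big]+4tF'\big[E_1+e^{-t}\big].
\]
Substituting $tF'=3t^{-1}\sinh t-3F$ gives \eqref{gplus}.

\subsection*{The complex self-dual case}
Here it is shorter to remove the two eigenvalues one at a time. By Theorem \ref{thm:bulk} it suffices to find the pointwise limit at $z=0$. Order the basis so that $\Omega_n$ has the form below, and for $G\in\cS_{n-2}$ and $x\in\C^{n-2}$ define $S_\lambda$ by
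\[
\Omega_n=\begin{pmatrix}0&0&1\\0&\Omega_{n-2}&0\\-1&0&0\end{pmatrix},\qquad S_\lambda=\begin{pmatrix}0&0&\lambda\\0&G&x\\-\lambda&-x^T&0\end{pmatrix}.
\]

\begin{lemma}\label{lem:one}
Let $F(\lambda,S)\ge0$ be invariant under $S\mapsto U^TSU$ for all unitary $U$ with $U^T\Omega_nU=\Omega_n$. Let $G$ be Gaussian, let $x$ be an independent standard complex normal vector, and put $N=G-\lambda\Omega_{n-2}$. Then, summing over the distinct eigenvalues of $X$,
\[
\E\sum_\lambda F(\lambda,S)=\frac1{\pi(n-1)!}\int_\C e^{-|\lambda|^2}\,\E\big[F(\lambda,S_\lambda)\,|\det N|^2(1+\|N^{-1}x\|^2)\big]\,d^2\lambda .
\]
\end{lemma}

\begin{proof}
Apply \eqref{KR} on $\C\mathbb P^{n-1}$, which has volume $\pi^{n-1}/(n-1)!$. Take for $\xi(v)$ the class of $Sv$ in the space $\{u:v^Tu=0\}/\C\Omega_nv$, of dimension $n-2$. The zero set consists of one projective line, of area $\pi$, for each eigenvalue. The compact symplectic group acts transitively, so it is enough to compute at $v=e_1$. There $\xi$ is the middle part of the first column of $S$, and $p_v(0)=\pi^{2-n}$. Conditionally on $\xi=0$ we have $S=S_\lambda$ with $\lambda$ standard complex normal. The derivative of $\xi$ is the matrix $(N,x)$, so the Jacobian is $\det(NN^*+xx^*)$.
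\end{proof}

Apply the lemma to the eigenvalue $\zeta_1$. The remaining eigenvalues are those of $\Omega_{n-2}^{-1}G$, and averaging over $x$ leaves the invariant weight $|\det N|^2(1+\|N^{-1}\|^2)$. Apply the lemma again, in size $n-2$, to the eigenvalue $\zeta_2$. Denote the new variables by $G\in\cS_{n-4}$ and $x$, and put $N_j=G-\zeta_j\Omega_{n-4}$ and $\Gamma_j=(N_jN_j^*)^{-1}$. Since $x^TN_1^{-1}x=0$, block inversion gives
\[
|\det N|^2=s^2|\det N_1|^2,\qquad\|N^{-1}\|^2=\tr\Gamma_1+\frac2s(1+x^*\Gamma_1x).
\]
Multiply by the second Jacobian $|\det N_2|^2(1+x^*\Gamma_2x)$ and average over $x$. The result is
\begin{equation}\label{rho2a}
\rho_{2,n}=\frac{e^{-|\zeta_1|^2-|\zeta_2|^2}}{\pi^2(n-1)!(n-3)!}\,\E\,|\det N_1N_2|^2\Big[(s^2+2s)(1+\tr\Gamma_1)(1+\tr\Gamma_2)+2s\tr\Gamma_1\Gamma_2\Big].
\end{equation}

We evaluate this by the duality \eqref{dual} with two determinants. Identify $\mathbb R^4$ with $\C^2$, so that $Q\in\cQ_2$ acts by $v\mapsto\mathfrak qv+\mathfrak q'\bar v$. Let $\eta$ be the complex linear map given by a $2\times2$ matrix $a$, and put $\mathbf N=N_1\oplus N_2$. After complexification $\eta$ splits as $a\oplus\bar a$. The determinant in \eqref{Pi} then has two factors, which are equal by transposition because $\mathbf N^T=-\mathbf N$. Hence
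\[
\Pi(N_1,N_2;\eta)=\det\begin{pmatrix}\mathbf N&a\\-a^*&\mathbf N^*\end{pmatrix}=|\det\mathbf N|^2\det\big(I+(\mathbf N^*)^{-1}a^*\mathbf N^{-1}a\big).
\]
By \eqref{dual} and a shift of $Q$, its mean is
\[
\E_Q\Big[\Phi_{n-4}(\zeta;Q)\exp\sum_{i,j}\big(\bar a_{ij}\mathfrak q_{ij}+a_{ij}\bar{\mathfrak q}_{ij}-|a_{ij}|^2\big)\Big].
\]
We compare coefficients in $a$ and $\bar a$, using $\det(I+L)=\exp(\tr L-\frac12\tr L^2+\cdots)$:
\[
\begin{array}{c|c|c}
\text{monomial}&\text{factor multiplying }|\det\mathbf N|^2&\text{factor multiplying }\Phi_{n-4}\\\hline
1&1&1\\
|a_{jj}|^2&\tr\Gamma_j&|\mathfrak q_{jj}|^2-1\\
|a_{11}a_{22}|^2&\tr\Gamma_1\tr\Gamma_2&(|\mathfrak q_{11}|^2-1)(|\mathfrak q_{22}|^2-1)\\
\bar a_{11}\bar a_{22}a_{12}a_{21}&-\tr\Gamma_1\Gamma_2&\mathfrak q_{11}\mathfrak q_{22}\bar{\mathfrak q}_{12}\bar{\mathfrak q}_{21}
\end{array}
\]
The mean in \eqref{rho2a} is therefore $\E_Q[\Phi_{n-4}(\zeta;Q)\,p(Q)]$, where
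\[
p(Q)=(s^2+2s)|\mathfrak q_{11}\mathfrak q_{22}|^2-2s\,\mathfrak q_{11}\mathfrak q_{22}\bar{\mathfrak q}_{12}\bar{\mathfrak q}_{21}.
\]
Lemma \ref{lem:laplace} holds for arbitrary $\zeta\in\mathcal K^m$. We apply it with $m=2$, $z=0$ and $\kappa_2=\pi$. Together with Stirling's formula it gives
\begin{equation}\label{O4}
g_-(t)=4\pi^2\lim_{n\to\infty}\rho_{2,n}=2\int_{\mathrm O(4)}e^{-t\|W_{12}\|^2}p(W)\,dW,
\end{equation}
where $W_{12}$ is the upper right real $2\times2$ block of $W$.

A Haar element of $\mathrm{SO}(4)$ has the form $v\mapsto U(\alpha_1v+\alpha_2\Omega_2\bar v)$. Here $U$ is Haar distributed on $\mathrm{SU}(2)$, and $(\alpha_1,\alpha_2)$ is an independent uniform unit vector in $\C^2$. The variables $\mathsf a=|\alpha_1|^2$ and $\mathsf u=|U_{11}|^2$ are independent and uniform on $[0,1]$. On this component $\mathfrak q=\alpha_1U$, so
\[
p(W)=\mathsf a^2(s^2\mathsf u^2+2s\mathsf u).
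\]
The other component is reached by first conjugating the second coordinate of $v$. The columns of $\mathfrak q$ are then $\alpha_1$ and $\alpha_2$ times the first column of $U$, so
\[
p(W)=s^2\mathsf a(1-\mathsf a)\mathsf u(1-\mathsf u).
\]
On both components $\|W_{12}\|^2=1-\mu\mu'$, where $\mu=2\mathsf a-1$ and $\mu'=2\mathsf u-1$. Add the two contributions and drop the terms that are odd under $(\mu,\mu')\mapsto(-\mu,-\mu')$. Then \eqref{O4} becomes
\[
g_-(t)=\tfrac12e^{-t}\,\E\,e^{t\mu\mu'}\big[t^2(1+\mu\mu')^2+t(1+\mu^2+2\mu\mu')\big].
\]
We have $\E e^{t\mu\mu'}=\Shi(t)/t$ and $\E\mu^2e^{t\mu\mu'}=(t\cosh t-\sinh t)/t^3$. The remaining terms are derivatives of the first identity, and \eqref{gminus} follows.

\subsection*{Expansions and screening}
As $t\to0$ we have $h(t)\sim\frac76t$, $E_1(t)\sim\log(1/t)$ and $\Shi(t)\sim t$. As $t\to\infty$,
\[
h(t)=\tfrac34-\tfrac1{4t^2}+O(e^{-t}),\qquad e^tE_1(t)\sim\sum_{j\ge0}\frac{(-1)^jj!}{t^{j+1}},\qquad 2e^{-t}\Shi(t)\sim\sum_{j\ge0}\frac{j!}{t^{j+1}}.
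\]
These give the stated expansions of $g_\pm$. Finally, integrate by parts using the primitives $t^{-1}\sinh t$, $t\sinh t$ and $te^{-t}$. Up to $o(1)$, the integrals of $h$, $g_+-h$ and $g_--h$ over $[0,L]$ are
\[
\tfrac34L-\tfrac58,\qquad\tfrac14L+\tfrac18,\qquad\tfrac14L-\tfrac38 .
\]
Hence $\int_0^\infty(1-g_\epsilon)\,dt=\iota/2$, which is the screening rule. This completes the proof of Theorem \ref{thm:pair}.\qed

\begin{thebibliography}{99}
\bibitem{AAKP} G. Akemann, N. Ayg\"un, M. Kieburg and P. P\"a\ss ler, \emph{Complex symmetric, self-dual, and Ginibre random matrices: analytical results for three classes of bulk and edge statistics}, J. Phys. A 58 (2025).
\bibitem{AFS} G. Akemann, Y. V. Fyodorov and D. V. Savin, \emph{Spectral density and eigenvector nonorthogonality in complex symmetric random matrices}, preprint (2025).
\bibitem{AMP} G. Akemann, A. Mielke and P. P\"a\ss ler, \emph{Spacing distribution in the two-dimensional Coulomb gas: surmise and symmetry classes of non-Hermitian random matrices at noninteger $\beta$}, Phys. Rev. E 106 (2022).
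\bibitem{ACSS} D. Armentano, G. Chinta, S. Sahi and M. Shub, \emph{Random and mean Lyapunov exponents for $\mathrm{GL}_n(\mathbb R)$}, arXiv:2206.01091.
\bibitem{AW} J.-M. Aza\"is and M. Wschebor, \emph{Level Sets and Extrema of Random Processes and Fields}, Wiley, 2009.
\bibitem{Bee} C. W. J. Beenakker, \emph{Random-matrix theory of quantum transport}, Rev. Mod. Phys. 69 (1997), 731--808.
\bibitem{BCSS} L. Blum, F. Cucker, M. Shub and S. Smale, \emph{Complexity and Real Computation}, Springer, 1998.
\bibitem{CXLR} Z. Chen, Z. Xiao, Y. Liu and S. Ryu, preprint on a duality between Hermitian and non-Hermitian level statistics (2026), cited from memory.
\bibitem{EKS} A. Edelman, E. Kostlan and M. Shub, \emph{How many eigenvalues of a random matrix are real?}, J. Amer. Math. Soc. 7 (1994), 247--267.
\bibitem{For06} P. J. Forrester, \emph{Quantum conductance problems and the Jacobi ensemble}, J. Phys. A 39 (2006), 6861--6870.
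\bibitem{For25} P. J. Forrester, \emph{Dualities for characteristic polynomial averages of complex symmetric and self dual non-Hermitian random matrices}, J. Phys. A 58 (2025).
\bibitem{Gin} J. Ginibre, \emph{Statistical ensembles of complex, quaternion, and real matrices}, J. Math. Phys. 6 (1965), 440--449.
\bibitem{GHS} R. Grobe, F. Haake and H.-J. Sommers, \emph{Quantum distinction of regular and chaotic dissipative motion}, Phys. Rev. Lett. 61 (1988), 1899.
\bibitem{HKKU} R. Hamazaki, K. Kawabata, N. Kura and M. Ueda, \emph{Universality classes of non-Hermitian random matrices}, Phys. Rev. Research 2 (2020), 023286.
\bibitem{Has} M. B. Hastings, \emph{Eigenvalue distribution in the self-dual non-Hermitian ensemble}, J. Stat. Phys. 103 (2001).
\bibitem{Hua} L. K. Hua, \emph{Harmonic Analysis of Functions of Several Complex Variables in the Classical Domains}, Amer. Math. Soc., 1963.
\bibitem{JPP} A. B. Jaiswal, A. Pandey and R. Prakash, \emph{Universality classes of quantum chaotic dissipative systems}, EPL 127 (2019), 30004.
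\bibitem{KKR} A. Kulkarni, K. Kawabata and S. Ryu, \emph{Non-linear sigma models for non-Hermitian random matrices in symmetry classes AI$^\dagger$ and AII$^\dagger$}, J. Phys. A 58 (2025).
\bibitem{LZ} D.-Z. Liu and L. Zhang, \emph{Phase transition of eigenvalues in deformed Ginibre ensembles}, preprint (2022).
\bibitem{MO} A. Maltsev and M. Osman, \emph{Bulk universality for complex non-Hermitian matrices with independent and identically distributed entries}, preprint (2023).
\bibitem{SS} A. Serebryakov and N. Simm, with an appendix by G. Dubach, \emph{Characteristic polynomials of random truncations: moments, duality and asymptotics}, arXiv preprint (2021).
\bibitem{SFT} H.-J. Sommers, Y. V. Fyodorov and M. Titov, \emph{$S$-matrix poles for chaotic quantum systems as eigenvalues of complex symmetric random matrices: from isolated to overlapping resonances}, J. Phys. A 32 (1999), L77.
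\bibitem{XCLR} Z. Xiao, Z. Chen, Y. Liu and S. Ryu, preprint on joint eigenvalue densities of non-Hermitian random matrices and Calogero scattering states (2026), cited from memory.
\end{thebibliography}

\end{document}
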